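# Rational and polynomial parametrization of homogeneous Diophantine equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The integer solutions of a system of homogeneous, or weighted homogeneous, equations are parametrized by a single tuple of integer-valued polynomials if and only if the rational solutions are parametrized by a single tuple of rational functions. The analogous criterion holds for finitely many tuples with integer coefficients. In particular, the cone over every smooth projective rational variety over $\mathbb Q$, of any dimension and degree, has a polynomial parametrization. The integer zeros of every nonsingular cubic form in sufficiently many variables are covered by finitely many polynomial solutions.

## Introduction

A system of polynomial equations over $\mathbb Q$ in $x_1,\dots,x_n$ is *weighted homogeneous* if each equation becomes homogeneous when the $x_j$ are given suitable positive integer degrees $a_j$. Its solution set $X\subset\mathbb A^n$ is then stable under
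$$\lambda\cdot x=(\lambda^{a_1}x_1,\dots,\lambda^{a_n}x_n).\tag1$$
A polynomial over $\mathbb Q$ is *integer-valued* if it maps integer points to integers. The *range* of a tuple of such polynomials is its set of values at integer points. The *rational range* of a tuple of rational functions over $\mathbb Q$ is its set of values at the rational points where it is defined.

A typical example is
$$F(x_1,\dots,x_n)=uv,\tag2$$
with $F$ a form. Over $\mathbb Q$ one solves for $v$. Over $\mathbb Z$ one has to produce all divisors of all values of $F$ by polynomials. Frisch and Vaserstein [FV2] did this for sums of two, three and four squares, using Gaussian integers and quaternions, and so parametrized Pythagorean quadruples, quintuples and sextuples. A general form has no such multiplicative structure.

The same difficulty arises for any rational parametrization. Clearing denominators gives only a multiple of the desired solution, and the common factor is usually unbounded. It is bounded when the parametrization has no base points. That case was settled by Frisch and Lettl [FL] for plane curves of genus $0$, and by Halter-Koch and Lettl [HL] for images of morphisms defined on all of $\mathbb P^m$. In another direction, Vaserstein [V] parametrized $SL_2(\mathbb Z)$ and a number of related equations. See [LN] and [N] for $SL_2$ over other rings, and [Gr] for small equations that remain open.

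We show that base points are never an obstacle: **for weighted homogeneous equations, rational parametrization and polynomial parametrization are equivalent** (Theorem 1). This covers all smooth projective rational varieties and equation (2) for every nonsingular $F$ (Theorem 2), as well as nonsingular cubic forms in many variables (Theorem 3). Homogeneity cannot be dropped, as $x^2-2y^2=1$ shows. Nor can one ask in general for a single tuple with integer coefficients, because none exists for Pythagorean triples [FV1]. We do not estimate the number of parameters.

The main step, Proposition 2, represents an arbitrary solution of a nonsingular system of congruences modulo $d$ by a polynomial taking the value $d$. It rests on a uniform vanishing theorem for zero-cycles on arithmetic surfaces, Proposition 1.

## 1. Bounded denominators

We treat an infinite family of solutions as one solution over a large ring. Carter, Keller and Paige used the compactness theorem of logic for a similar purpose; see [M].

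**Definition.** Fix a nonempty set $I$. Let $B=\mathbb Z^I\otimes\mathbb Q$ be the ring of families $(b_i)_{i\in I}$ of rational numbers having a common denominator. For a family $L=(L_i)$ of number fields of equal degree, put
$$B_L=\Big(\prod_i O_{L_i}\Big)\otimes\mathbb Q.$$
For the constant family $K$ this is $B_K=B\otimes K$. A *modulus* is an element of $B$ with no zero component.

If all $L_i$ contain $K$, then $B_L$ is finite projective over $B_K$. A family $\mathfrak a=(\mathfrak a_i)$ of ideals gives an ideal $(\prod\mathfrak a_i)\otimes\mathbb Q$ of $B_L$, also written $\mathfrak a$. We need three elementary facts.

**(B1)** These are exactly the finitely generated ideals, since every $\mathfrak a_i$ has two generators. The ideal $\mathfrak a$ does not change if the $\mathfrak a_i$ are multiplied by divisors of a fixed positive integer. By finiteness of the class number, finitely generated ideals of $B_K$ are therefore principal. For families of nonzero ideals, $\mathfrak a$ is an invertible module, its isomorphism class depends only on the classes of the $\mathfrak a_i$, and $\mathfrak a\oplus\mathfrak b\cong B_L\oplus\mathfrak{ab}$.

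**(B2)** Given a modulus $d$ and an open cover of $\operatorname{Spec}B/d$, we can write $d=d^{(1)}\cdots d^{(m)}$ with pairwise comaximal factors, each $\operatorname{Spec}B/d^{(j)}$ lying in one member of the cover.

To see this, assume that $d\in\mathbb Z^I$ and that the members are the sets $b^{(j)}\ne0$ with $b^{(j)}\in\mathbb Z^I$. The numbers $\gcd(d_i,b_i^{(1)},\dots,b_i^{(m)})$ divide a fixed integer $D>0$. Assign the $p$-part of $d_i$ to an index $j$ for which $v_p(b_i^{(j)})$ is least. Then $\gcd(d_i^{(j)},b_i^{(j)})$ divides $D$.

**(B3)** A point of a separated scheme with values in a subring of a product of fields is determined by its components. Every family of rational points of a projective variety is a $B$-point, as one sees by taking primitive integer coordinates.

## 2. Curves

Bloch [Bl] and Kato and Saito [KS] proved finiteness theorems for zero-cycles on arithmetic surfaces. We need rational equivalences of bounded complexity, which is what working over $B$ expresses. To get them we adapt to Jacobians a device of Carter and Keller [CK], also used in [V]: unbounded powers with almost coprime exponents.

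**Definition.** A *family of curves* over a number field $K$ is a finite flat morphism $\mathcal C\to\mathbb A^r\times\mathbb P^1$ of degree $k\geq1$, with coordinates $(t,x)$ on the target, together with polynomials $g(t)\neq0$ and $\Delta(t,x)$, such that:

* **(C1)** every fibre $\mathcal C_t$ is geometrically integral, and is smooth if $g(t)\ne0$;
* **(C2)** $\Delta$ is monic in $x$, and the morphism is étale where $x\ne\infty$ and $\Delta\ne0$;
* **(C3)** over some finite extension $K'/K$, the smooth locus of $\mathcal C\to\mathbb A^r$ has a section $o$.

Let $\Omega\subset\mathbb A^{r+1}$ be the set $g\Delta\ne0$, and let $\mathcal C^\circ$ be its preimage. We write $\mathcal O(1)$ for the bundle pulled back from $\mathbb P^1$, and $x=X_1/X_0$.

**Lemma 1.** *Let $V$ be a smooth, projective, geometrically connected $K$-variety of dimension $r+1\ge2$. For every closed point $v$ there are a family of curves and a morphism $\mathcal C\to V$ which maps $\mathcal C^\circ$ isomorphically onto a neighbourhood of $v$.*

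*Proof.* General forms $G_0,\dots,G_{r+1}$ over $K$ of degree $e\ge r+2$ define a finite flat map $G:V\to\mathbb P^{r+1}$. Let $\mathcal C$ be its base change along
$$(t,(X_0:X_1))\longmapsto(X_0:t_1X_0:\dots:t_rX_0:X_1).$$
This map is an open immersion on $X_0\ne0$ and contracts $X_0=0$ to the point $z=(0:\dots:0:1)$. The fibre $\mathcal C_t$ is cut out in $V$ by the forms $G_j-t_jG_0$, $1\le j\le r$.

Benoist [Be] proved that on a geometrically integral Cohen–Macaulay projective variety of dimension at least $2$, the forms of degree $e$ which fail to cut out a geometrically integral divisor have codimension at least $e-1$. Applying this $r$ times, we see that for fixed $t$ the tuples $G$ with $\mathcal C_t$ not geometrically integral have codimension greater than $r$. So for general $G$ all fibres are geometrically integral.

By Bertini's theorem, applied also to the forms through a geometric point over $v$, a general $G$ satisfies $G_0(v)\ne0$, is étale over $z$ and over $G(v)$, and has a smooth fibre $\mathcal C_t$ through $v$. This gives $g$. A point of $G^{-1}(z)$ gives $o$. A form which vanishes on the branch locus but not at $z$ or $G(v)$ gives $\Delta$. ∎

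For a projective curve $C$ over a ring, $K_0(C)$ denotes the Grothendieck group of vector bundles. Since $C$ has an ample line bundle, every sheaf which locally has a finite resolution by finite free modules has a class in $K_0(C)$, and these classes are additive in exact sequences [W, Ch. II].

**Proposition 1.** *Let $\mathcal C$ be a family of curves over $K$, let $\mathfrak d$ be a family of nonzero ideals of $O_K$, and let $P\in\mathcal C^\circ(B_K/\mathfrak d)$. Then $\mathfrak d$ is a product of two comaximal factors such that the following holds when $\mathfrak d$ is replaced by either of them.*

*The coordinate $t(P)$ has a lift $t\in B_K^r$ for which the closed subscheme $Z\cong\operatorname{Spec}B_K/\mathfrak d$ of $C=\mathcal C_t$ defined by $P$ satisfies*
$$[\mathcal O_Z]=0\quad\text{in }K_0(C).$$

*Proof.* We find one integer $e$ which kills the classes of points modulo large primes. We then express $[\mathcal O_Z]$ as $e$ times a combination of such classes.

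*Step 1: the choice of $t$.* For an integer $M>1$ put $R=O_K[1/M]$ and $\Lambda_L=(\prod O_{L_i})[1/M]$. Choose $M$ so that $\mathcal C$ has a model over $R$ satisfying (C1)–(C3), all residue fields of $R$ have more than $\deg_x\Delta$ elements, and $P$ comes from $\mathcal C^\circ(\Lambda_K/\mathfrak d)$. Lift $t(P),x(P)$ to $t^0,x^0$ over $\Lambda_K$.

By [BLR, 9.3, Theorem 1], $\mathcal J=\operatorname{Pic}^0(\mathcal C/\mathbb A^r_R)$ is a quasi-projective group scheme. It is proper over $g\neq0$.

Choose primes $v_0,v_1$ of $R$ with different residue characteristics $p_0,p_1$, and points $\tau_j$ of $\mathbb A^r$ modulo $v_j$ with $g(\tau_j)\ne0$. Let $e_j$ be the number of rational points on the Jacobian of $\mathcal C_{\tau_j}$. With $h^+$ the narrow class number of $K$, put
$$c=k!\,h^+,\qquad e=k\,c\,e_0e_1.$$

The pairs $(Q,\xi)\in\mathcal C^\circ_{K'}\times_{\mathbb A^r}\mathcal J$ with
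$$e\xi=Q-o\tag3$$
form a finite étale cover of $\Omega_K$. Let $\widetilde\Omega\to\Omega_K$ be a connected Galois cover, with group $\Gamma$, which splits it completely. By Hilbert's irreducibility theorem, its fibre over some $(t_*,x_*)\in\Omega(K)$ is the spectrum of a field. By Chebotarev's theorem there is a finite set $S$ of primes of $R$ whose Frobenius classes in this field exhaust $\Gamma$. We take them different from $v_0,v_1$, and so large that the cover has good reduction and $(t_*,x_*)$ reduces into $\Omega$.

The set $S\cup\{v_0,v_1\}$ can be made to avoid any given finite set. Make all these choices twice, with disjoint sets of primes, and split $\mathfrak d$ into its part supported on the first set and the rest. Each factor avoids one of the two sets. We may thus assume that every $\mathfrak d_i$ is prime to $S\cup\{v_0,v_1\}$.

Now choose $t_i$, with the entries of $t_i-t_i^0$ in $\mathfrak d_i$, such that $t_i\equiv t_*$ modulo $S$, $t_i\equiv\tau_j$ modulo $v_j$, and
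$$v(g(t_i))\text{ is bounded independently of }i,\text{ for each }v\mid M.\tag4$$
By the Chinese remainder theorem it suffices to achieve (4) at one prime $v$. Since $g(t^0)$ is a unit modulo $\mathfrak d$, the numbers $\min(v(g(t_i^0)),v(\mathfrak d_i))$ are bounded above. Let $\alpha_i$ generate $\mathfrak d_i$ at $v$. The polynomial $\lambda\mapsto g(t_i^0+\alpha_i\lambda)$ has a constant or top-degree coefficient whose valuation is bounded above. By interpolation, so does one of its values on $\{0,\dots,\deg g\}^r$. A lower bound is automatic, so (4) can be met.

Write $C_i$ for the curve at $t_i$ and $J_i$ for its Jacobian. We also regard $C$ as a curve over $\Lambda_K$. Classes in $K_0(C)$ are always taken after tensoring with $\mathbb Q$.

*Step 2: points modulo primes.* Let $\kappa$ be the genus of the smooth fibres and put $s=\kappa+1$. Consider a smooth fibre over $\mathbb F_q$. If $q$ exceeds a constant $q_0$, then every rational point of its Jacobian is the class of a divisor
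$$(P_1-P_1')+\dots+(P_s-P_s'),\qquad P_a,P_a'\in\mathcal C^\circ(\mathbb F_q).\tag5$$
Indeed, only boundedly many points lie outside $\mathcal C^\circ$. By Weil's bounds there are $q+O(\sqrt q)$ points left, and each nontrivial character of the Jacobian has sum $O(\sqrt q)$ over them. The number of representations (5) is therefore $(1+o(1))q^{2s-\kappa}+O(q^s)$, which is positive for large $q$.

Call a family of primes $\mathfrak p=(\mathfrak p_i)$ of $R$ *good* if $\mathfrak p_i\nmid g(t_i)$ and the residue fields $F_i$ have more than $q_0$ elements. A family $P'\in\prod C_i(F_i)$ is a section of $C$ over $\prod F_i$, and its structure sheaf has a class $[P']\in K_0(C)$.

The ring $\prod F_i$ has trivial Picard group. By (5) and (B3), the group of line bundles of degree zero on the curve over $\prod F_i$ is $\prod J_i(F_i)$. For any line bundle $\mathcal L$ on this curve, $[\mathcal L(P')]-[\mathcal L]=[P']$. Hence
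$$\gamma:\prod_iJ_i(F_i)\to K_0(C),\qquad\gamma(\mathcal L)=[\mathcal L]-[\mathcal O/\mathfrak p\mathcal O]$$
is a homomorphism, and it sends a family of divisors (5) to $\sum([P_a]-[P'_a])$. Since $\mathfrak p$ is principal in $B_K$, the reductions of $\mathcal O$ and $\mathcal O(-1)$ modulo $\mathfrak p$ have class zero. Thus
$$\gamma\big(\mathcal O(kP')\otimes\mathcal O(-1)\big)=k[P'].\tag6$$

*Step 3: multisections.* Call $x\in\Lambda_K$ *admissible* if, for every $i$, the fibre of $C_i$ over $x_i$ is the spectrum of a field $L_i$, and $\Delta(t_i,x_i)$ is prime to $g(t_i)$ in $R$. Because $\Delta$ is monic, the second condition can be ensured by congruences at the primes of $R$ dividing $g(t_i)$.

For admissible $x$, the tautological points $Q_i\in C_i(L_i)$ form a point $Q\in C(\Lambda_L)$, since their affine coordinates satisfy fixed monic equations over $R[t,x]$. By (4), $g(t)$ and $\Delta(t,x)$ generate the unit ideal of $\Lambda_K$. So $Q$ lies in the smooth locus and is a Cartier divisor on the base change $C_L$. Put
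$$\eta=\mathcal O(kQ)\otimes\mathcal O(-1)\in\mathcal J(\Lambda_L).$$

We claim that *for every $n\in\mathbb Z^I$, the family $(n_i\eta_i)$ is again a point of $\mathcal J(\Lambda_L)$.* Embed $\mathcal J$ in some $\mathbb P^m\times\mathbb A^r_R$. Its boundary in the closure $\overline{\mathcal J}$ lies over $g=0$. The point $n_i\eta_i\in\mathcal J(O_{L_i}[1/M])$ defines a rank one summand of $O_{L_i}^{m+1}$. The product of these summands gives a point of $\overline{\mathcal J}(\Lambda_L)$.

The ideal of the reduced boundary pulls back to a finitely generated ideal of $\Lambda_L$. This ideal contains $g(t)$, and it becomes the unit ideal in each $O_{L_i}[1/M]$. By (4) it contains a fixed power of $M$, so it is the unit ideal. This proves the claim.

*Step 4: torsion.* We show that
$$e[P']=0\tag7$$
for every good $\mathfrak p$ and every family $P'$ of points $P'_i\in C_i(F_i)$ lying in $\mathcal C^\circ$.

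Put $h_i=|J_i(F_i)|$ and $E_i=K(J_i[h_i])$. Hilbert's irreducibility theorem holds in arithmetic progressions. We can therefore choose an admissible $x\in O_K^I$, with $x_i\equiv x(P'_i)$ modulo $\mathfrak p_i$, such that $L_i$ is linearly disjoint from $E_i$. As the fibre is étale at $\mathfrak p_i$, there is a prime $\mathfrak P_i$ of $L_i$ with residue field $F_i$ at which $Q_i$ reduces to $P'_i$. Let $\xi$ be the reduction of $\eta$ modulo $\mathfrak P$.

For $n\in\mathbb Z^I$, the point $(n_i\eta_i)$ is represented by a line bundle $\mathcal L$ on $C_L$, because $C_L$ has a section. For a family $\mathfrak a$ of nonzero ideals of the $O_{L_i}$, let $\varphi(\mathfrak a)\in K_0(C)$ be the direct image of
$$[\mathcal L/\mathfrak a\mathcal L]-[\mathcal O/\mathfrak a\mathcal O]=([\mathcal L]-1)(1-[\mathfrak a])$$
under the finite locally free map $C_L\to C$. By (B1), $\varphi$ is a homomorphism on $\prod\operatorname{Cl}(L_i)$. We have $\varphi(\mathfrak P)=\gamma(n\xi)$. If $\mathfrak r$ is a family of primes of good reduction and each $n_i$ kills $J_i(O_{L_i}/\mathfrak r_i)$, then $\mathcal L$ is trivial modulo $\mathfrak r$, and $\varphi(\mathfrak r)=0$.

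We now choose such primes, suppressing the index $i$. Let $H$ be the Hilbert class field of $L$. By linear disjointness, $H\cap EL=E'L$ with $E'\subset E$ abelian over $K$. Since $E'L/L$ is unramified, the inertia groups of $E'/K$ at finite primes have order at most $k$. So $c$ kills $\operatorname{Gal}(E'L/L)$. The Artin symbol of $\mathfrak P^c$ therefore extends to an element $\rho\in\operatorname{Gal}(EH/EL)$.

Fix $j\in\{0,1\}$ and let $m$ be the prime-to-$p_j$ part of $h$. Extend a Frobenius element at $v_j$ of $K(J[m])/K$ to $\sigma\in\operatorname{Gal}(EH/L)$. Choose large primes $\mathfrak r,\mathfrak r'$ of $L$, of degree one over $K$, with Frobenius elements $\sigma$ and $\sigma\rho$. Then
$$\mathfrak P^c\sim\mathfrak r'\mathfrak r^{-1}\quad\text{in }\operatorname{Cl}(L).$$
The rational $m$-torsion of $J$ modulo $\mathfrak r$ or $\mathfrak r'$ is isomorphic to that modulo $v_j$, so it is killed by $e_j$. Let $n^{(j)}$ be the exponent of $J(O_L/\mathfrak r)\times J(O_L/\mathfrak r')$. Then $\gcd(n^{(j)},m)$ divides $e_j$.

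Restoring the index and applying $\varphi$, we obtain $c\,\gamma(n\xi)=0$ for every multiple $n$ of $n^{(j)}$ in $\mathbb Z^I$. This also holds for multiples of $h$. Since $p_0\ne p_1$, each $\gcd(n_i^{(0)},n_i^{(1)},h_i)$ divides $e_0e_1$. Thus $e_0e_1$ is a sum of three such multiples, and $c\,e_0e_1\gamma(\xi)=0$. Together with (6) this gives (7).

*Step 5: divisibility.* Choose $x_i\in x_i^0+\mathfrak d_i$ with $x_i\equiv x_*$ modulo $S$ and with $\Delta(t_i,x_i)$ prime to $g(t_i)$ in $R$. These conditions are compatible, since $g(t_i)$ is prime to $S$ and to $\mathfrak d_i$ in $R$.

The fibre of $\widetilde\Omega$ over $(t_i,x_i)$ has the same Frobenius classes at $S$ as the fibre over $(t_*,x_*)$. No proper subgroup of a finite group meets every conjugacy class. Hence this fibre is the spectrum of a field $\widetilde L_i$, and every element of $\Gamma$ is the Frobenius element of a prime above $S$. The connected cover $\mathcal C^\circ$ is a quotient of $\widetilde\Omega$, so $x$ is admissible and $L_i\subset\widetilde L_i$.

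The coordinate ring of the fibre of $C$ over $x$ maps to $B_L$. Comparing discriminants shows that this map is an isomorphism where $\Delta(t,x)$ is invertible, in particular modulo $\mathfrak d$. So $P$ defines a surjection $B_L\to B_K/\mathfrak d$. Its kernel is a family $\mathfrak a$ of nonzero ideals, and
$$[\mathcal O_Z]=[Q_*B_L]-[Q_*\mathfrak a].\tag8$$
Both terms have classes, as $Q$ is a Cartier divisor on $C_L$.

Consider the intersection of $\widetilde L_i$ with the Hilbert class field of $L_i$. On this field, $\mathfrak a_i$ has the same Artin symbol as some prime $\mathfrak s_i$ of $L_i$ above $S$. By Chebotarev's theorem, the class of $\mathfrak a_i\mathfrak s_i^{-1}$ contains infinitely many primes $\mathfrak q_i$ of degree one over $K$ that split completely in $\widetilde L_i$. Take them so large that the primes $\mathfrak p_i$ below them form a good family, the covers of Step 1 have good reduction there, and $(t_i,x_i)$ reduces into $\Omega$.

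By (B1), $\mathfrak q\cong\mathfrak a$ as $B_L$-modules. So (8) gives $[\mathcal O_Z]=[P']$, where $P'$ is $Q$ modulo $\mathfrak q$.

Each $\mathfrak p_i$ splits completely in $\widetilde L_i$. It therefore has a factor $\mathfrak p'_i$ of degree one in $K'$, and (3) is solvable over $F_i$. That is, $P'-o'=e\xi$ with $\xi\in\prod J_i(F_i)$, where $o'$ is $o$ modulo $\mathfrak p'$. Since $\mathfrak p'$ is principal in $B_{K'}$, the analogue of (8) for $o$ gives $[o']=0$. Hence
$$[\mathcal O_Z]=[P']-[o']=e\,\gamma(\xi).$$
This is zero by (5) and (7). ∎

## 3. Congruences

We now turn the relation in $K_0$ into a matrix, and then replace the coefficients of that matrix by indeterminates. Let $C=\mathcal C_t$ be a curve over $B_K$ as above. It is covered by the affine charts $x\ne\infty$ and $x\ne0$. Let $A$ be the coordinate ring of their intersection.

**Lemma 2.** *Let $\mathcal G$ be a vector bundle on $C$ with $[\mathcal G]=[\mathcal O(a)\oplus\mathcal O^{m-1}]$. For large $l$, the bundle $\mathcal G\oplus\mathcal O^l$ is free on both charts, with a transition matrix which is a product of elementary matrices over $A$ and $\operatorname{diag}(x^a,1,\dots,1)$.*

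*Proof.* Write $\mathcal E\approx\mathcal E'$ if there are isomorphisms $\mathcal E\to\mathcal E'$ over the two charts whose quotient has trivial class in $K_1(A)$. This equivalence relation respects direct sums. An exact sequence of bundles splits on each chart, and the splittings differ by a unipotent automorphism. So its middle term is equivalent to the sum of the outer terms.

It follows that $\mathcal G\oplus\mathcal E\approx\mathcal O(a)\oplus\mathcal O^{m-1}\oplus\mathcal E$ for some bundle $\mathcal E$. Now $\mathcal E$ is a quotient of a sum of copies of some $\mathcal O(-b)$, and $\mathcal O(-b)\oplus\mathcal O(b)\approx\mathcal O^2$. After adding further summands we may therefore take $\mathcal E$ trivial. A matrix with trivial class in $K_1(A)$ is stably a product of elementary matrices, which finishes the proof. ∎

**Proposition 2.** *Let $V$ be a smooth quasi-projective scheme over $\mathbb Q$, let $d\in B$ be a modulus, and let $P\in V(B/d)$. Then there are an open set $U\subset\mathbb A^N_{\mathbb Q}$, a point $w\in U(B)$, a nonzero polynomial $\delta$ over $\mathbb Q$, and a morphism*
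$$\pi:U\cap\{\delta=0\}\to V$$
*such that $\delta(w)B=dB$ and $\pi(w\bmod d)=P$.*

*Proof.* Suppose the assertion holds for each factor of a pairwise comaximal factorization of $d$. Then it holds for $d$: take $\delta=\prod\delta_j$ on $\prod U_j$, and remove the sets where two of the $\delta_j$ vanish. The assertion also passes from $V$ to an open subscheme containing $P$, by shrinking $U$, and from $V\times\mathbb P^2$ to $V$.

By (B2) and resolution of singularities, we may thus assume that $V$ is smooth, connected, projective and of dimension at least $2$. It is geometrically connected over the number field $K=H^0(V,\mathcal O)$. The point $P$ makes $B/d$ a $K$-algebra, so $B/d=B_K/\mathfrak d$ with $\mathfrak d$ finitely generated. By Lemma 1, (B2) and Proposition 1, we may assume that $P$ comes from $Z\subset C=\mathcal C_t$ with $[\mathcal O_Z]=0$.

Write $\mathfrak d=\alpha B_K$ and lift $x(P)$ to $x^0\in B_K$. By étaleness, the ideal sheaf $\mathcal I$ of $Z$ is generated near $Z$ by the regular sequence $x-x^0,\alpha$. For large $a$, choose global generators $f_0,\dots,f_m$ of $\mathcal I(a)$ with $f_0=(X_1-x^0X_0)^a$.

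The Koszul resolution shows that the kernel of $\mathcal O^{m+1}\to\mathcal I(a)$ is a vector bundle of rank $m$, and that its dual $\mathcal G$ fits into an exact sequence
$$0\to\mathcal O(-a)\to\mathcal O^{m+1}\xrightarrow{(s_0,\dots,s_m)}\mathcal G\to\mathcal O_Z\to0.\tag9$$
Hence $[\mathcal G]=[\mathcal O(a)\oplus\mathcal O^{m-1}]$. Appending zeros to the list of generators adds trivial summands to $\mathcal G$. So we may assume that $\mathcal G$ itself has a transition matrix as in Lemma 2.

The coordinates of $t$ are $B$-linear combinations of a basis of $K$. The entries of the elementary matrices are finite $B$-linear combinations of regular functions on the part $x\ne0,\infty$ of $\mathcal C$. Replace all these coefficients by independent indeterminates. We obtain an affine space $T$ over $\mathbb Q$, a curve $\mathcal C_T=\mathcal C\times_{\mathbb A^r_K}T_K$, and a vector bundle $\mathcal G_T$ on it. At a certain point of $T(B)$ they specialize to $C$ and $\mathcal G$.

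By Serre's vanishing theorem, $H^1(\mathcal C_T,\mathcal G_T(b))=0$ for some $b>0$. The formation of $H^0(\mathcal C_T,\mathcal G_T(b))$ then commutes with every base change. Consider the sections
$$s'_j=X_0^bs_j+X_1^bs_{j+1}\qquad(0\le j\le m,\quad s_{m+1}=0)$$
of $\mathcal G(b)$. On $x\ne\infty$ they differ from the $s_j$ by a unitriangular matrix. Along $x=\infty$ they generate $\mathcal G(b)$: there $f_0$ is invertible and $\sum f_js_j=0$, so $s_1,\dots,s_m$ generate $\mathcal G$. The cokernel of $(s'_j):\mathcal O^{m+1}\to\mathcal G(b)$ is therefore again $\mathcal O_Z$.

Each $s'_j$ is a $B$-linear combination of sections of $\mathcal G_T(b)$. Replace these coefficients by indeterminates as well. We now have a curve over an affine space $\mathbb A^N_K$, and on it a map from $\mathcal O^{m+1}$ to a bundle of rank $m$. Let $Y$ be the subscheme defined by the maximal minors of this map. It is proper over $\mathbb A^N_{\mathbb Q}$, and it maps to $V$. Its base change at the point $w\in B^N$ given by the original coefficients is $Z=\operatorname{Spec}B/d$.

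Thus, over each point in the image of $w$, the fibre of $Y$ is empty or is one reduced rational point. By properness and Nakayama's lemma, $Y\to\mathbb A^N$ is a closed immersion over an open set $U$ containing this image. Moreover $Y_U\ne U$, because $d_i\ne0$ makes the fibre at each component $w_i$ empty.

The total space of the curve is Cohen–Macaulay of dimension $N+1$. On such a scheme, the maximal minors of an $m\times(m+1)$ matrix define a subscheme whose components have codimension at most $2$, and which is Cohen–Macaulay when equality holds [EN]. So $Y_U$ has pure dimension $N-1$ and no embedded components. It is therefore defined in $U$ by one polynomial $\delta$. The map $Y_U\to V$ is the required $\pi$. ∎

## 4. Denominators

The base points of a rational map can be removed by blowing up smooth centres. Proposition 2 will carry us through one blow-up at a time. To keep the congruences nonsingular we need some geometry of blow-ups.

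**Definition.** An irreducible variety is *uniformly rational* if it is covered by charts, that is, by open sets isomorphic to open subsets of affine space.

Part (a) of the next lemma and the localization argument used for (b) go back to Gromov [G, §3.5]; see also [BB]. We include proofs valid over $\mathbb Q$.

**Lemma 3.** *Let $Y$ be uniformly rational over $\mathbb Q$.*

*(a) The blow-up of $Y$ along a smooth proper closed subscheme is uniformly rational.*

*(b) Every morphism $\Phi:U\to Y$, with $U$ open in $\mathbb A^N$, extends to a smooth morphism on a neighbourhood of $U\times0$ in some $\mathbb A^N\times\mathbb A^l$.*

*(c) There is a morphism $U\to Y$, with $U$ open in an affine space, which is surjective on rational points.*

*Proof.* (a) Work in a chart, near a closed point $z$ of the centre. We may assume that the centre has codimension at least $2$. A general linear projection exhibits it near $z$ as a graph over a smooth hypersurface. After a triangular change of coordinates it is given by $f(x')=0$, $x''=0$.

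Let $p$ be a closed point of the blow-up above $z$. If $f$ does not generate the exceptional ideal at $p$, then some $x''_j$ does. In that case replace $x'$ by $x'+x''_jb$, where $b$ is a rational vector with $\partial_bf(z)\ne0$. In the new coordinates the centre has the same equations, and $f$ is a generator at $p$. So $p$ lies in the chart $x''=f(x')y$, with coordinates $(x',y)$.

(b) Let $Y_0\subset\mathbb A^n$ be a chart meeting $\Phi(U)$. Let $h$ be a nonzero polynomial vanishing outside $\Phi^{-1}(Y_0)$. Using addition in $\mathbb A^n$, define a rational map to $Y$ by
$$\Phi'(y,z)=\Phi(y)+h(y)^\nu z,\qquad z\in\mathbb A^n.\tag{10}$$
We claim that for large $\nu$ it is regular along $U\times0$ and restricts there to $\Phi$.

Cover $U$ by finitely many affine open sets $U_1$, each mapping into an affine open set $Y_1\subset Y$. Let $f$ be one of finitely many generators of $\mathcal O(Y_1)$, and write $f=p/q$ in lowest terms on $\mathbb A^n$. Then $q(\Phi)$ is a unit of $\mathcal O(U_1)[1/h]$. For large $\nu$, Taylor expansion gives
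$$f(\Phi')=\frac{f(\Phi)+\sum z_jb_j}{1+\sum z_jc_j},\qquad b_j,c_j\in\mathcal O(U_1)[z],$$
which proves the claim.

The map $\Phi'$ is smooth at $(y,0)$ if $h(y)\ne0$ or if $\Phi$ is smooth at $y$. Any given $y$ satisfies $h(y)\ne0$ for suitable $Y_0$ and $h$. Noetherian induction on the nonsmooth locus in $U$ completes the proof.

(c) Begin with the inclusion of one chart. Apply (10) once for each chart $Y_0$ of a finite cover, each time taking the full domain of definition. Old values are retained at $z=0$. Fixing a rational $y$ with $h(y)\ne0$ adds all of $Y_0(\mathbb Q)$. ∎

The next statement requires no homogeneity.

**Proposition 3.** *Let $X\subset\mathbb A^n$ be closed, and let $f$ be a tuple of rational functions with rational range in $X(\mathbb Q)$. There are polynomials $p_1,\dots,p_n,q\in\mathbb Z[y_1,\dots,y_N]$, with $q\neq0$, and an integer $D>0$ with the following properties. The tuple $(p_1/q,\dots,p_n/q)$ satisfies the equations of $X$ identically. Every integer point in the rational range of $f$ is its value at some $y\in\mathbb Z^N$ with $q(y)\mid D$.*

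*Proof.* Call $\mathbf y\in Y(B)$ *liftable* if $\mathbf y=\Phi(s)$ for a morphism $\Phi:U\to Y$, where $U$ is open in an affine space and $s\in U(B)$. By (B3), every point of $\mathbb P^m(B)$ is liftable, with $U=\mathbb A^{m+1}\setminus0$.

Let $Y$ be uniformly rational and let $Y'\to Y$ be a blow-up with smooth centre. Let $\mathbf y'\in Y'(B)$ have no component on the exceptional divisor, and suppose that its image is liftable, say equal to $\Phi(s)$. We show that $\mathbf y'$ is liftable.

By Lemma 3(b), we may assume that $\Phi:U\to Y$ is smooth, with $U\subset\mathbb A^l$. The preimage $V\subset U$ of the centre is then smooth. Its ideal pulls back under $s$ to $dB$ for a modulus $d$. Apply Proposition 2 to $(s\bmod d)\in V(B/d)$, obtaining $U_1,w,\delta,\pi$.

On $U_1$, consider the coherent sheaf of pairs
$$(\sigma,\ell)\in\mathcal O^l\oplus\mathcal O\quad\text{such that}\quad\sigma=\ell\pi\ \text{ on }\{\delta=0\}.$$
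As $U_1$ is quasi-affine, this sheaf is generated by finitely many global sections $(\sigma_j,\ell_j)$. It contains $\delta\mathcal O^l\oplus0$, and locally it contains $(\tilde\pi,1)$ for a lift $\tilde\pi$ of $\pi$. Hence $(s,1)$ lies in the $B$-module generated by the $(\sigma_j,\ell_j)(w)$, because this can be checked locally on $\operatorname{Spec}B$. Let $z^0_j\in B$ be its coefficients. The rational map
$$\psi(y,z)=\frac{\sum z_j\sigma_j(y)}{\sum z_j\ell_j(y)}$$
is a morphism to $U$ on an open set containing $(w,z^0)$. It sends $(w,z^0)$ to $s$, and it agrees with $\pi$ where $\delta=0$.

The ideal of $V$ therefore pulls back under $\psi$ to $\delta\mathcal N$ for an ideal sheaf $\mathcal N$. Since $\delta(w)B=dB$ and $d$ is not a zero divisor, $\mathcal N$ pulls back to the unit ideal at $(w,z^0)$. Remove the zero set of $\mathcal N$. By the universal property of blowing up, $\Phi\psi$ now lifts to $Y'$. By (B3), the lift sends $(w,z^0)$ to $\mathbf y'$, as required.

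Now let $f$ be defined on $U_0\subset\mathbb A^m$. Take for $I$ the set of integer points in its rational range, which we may assume nonempty. By Hironaka's theorem, $f$ extends to a morphism $Y\to\mathbb P^n$, where $Y$ is obtained from $\mathbb P^m$ by blow-ups with smooth centres away from $U_0$. Choose a preimage in $U_0(\mathbb Q)$ of each element of $I$. These preimages form a point of $Y(B)$, which is liftable by Lemma 3(a) and induction.

We obtain a morphism from an open set $U\subset\mathbb A^N$ to the closure of $X$ in $\mathbb P^n$, and a point $w\in U(B)$ mapping to the tautological family of integer points. That family lies in $\mathbb A^n(B)$. We may therefore shrink $U$ so that it maps to $X$. The coordinates of the map are then $p_j/q$, with $q$ nowhere zero on $U$, so $q(w)$ is a unit of $B$. Rescale the variables to make all $w_i$ integral, and clear the denominators of the coefficients. The integers $q(w_i)$ then divide a fixed $D$. ∎

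**Theorem 1.** *Let $X\subset\mathbb A^n$ be defined by weighted homogeneous equations over $\mathbb Q$.*

*(a) $X(\mathbb Z)$ is the range of a single tuple of integer-valued polynomials if and only if $X(\mathbb Q)$ is the rational range of a single tuple of rational functions.*

*(b) $X(\mathbb Z)$ is a finite union of ranges of tuples of polynomials with integer coefficients if and only if $X(\mathbb Q)$ is a finite union of rational ranges of tuples of rational functions.*

*Proof.* Every rational solution arises from an integer solution by (1). Adding the parameter $\lambda$ proves both "only if" statements.

Conversely, let $f$ have rational range in $X(\mathbb Q)$, and take $p_j,q,D$ from Proposition 3. Applying (1) with $\lambda=y_0q/D$ gives the polynomial solution
$$G_j(y_0,y)=(y_0/D)^{a_j}\,q(y)^{a_j-1}p_j(y)\qquad(1\le j\le n).$$
Putting $y_0=D/q(y)$ shows that every integer point in the rational range of $f$ is a value of $G$ at an integer point. It remains to discard the non-integral values, which is done by congruences (compare [F], [FL]).

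Let $M$ be a common denominator of the coefficients of $G$. The integer points where $G$ is integral form a union of classes modulo $M$. For each such class $c$, the tuple $G(c+Mz)$ has integer coefficients. This proves (b).

For $p^\nu\,\|\,M$, let $T_p$ be the set of classes modulo $p^\nu$ on which $G$ is $p$-integral. It contains $0$. Choose a surjection $\mathbb Z/p^b\to T_p$ with $b$ large. By Mahler's theorem, it is induced by a tuple of integer-valued polynomials in one variable. The Chinese remainder theorem combines these tuples into one tuple $\theta$. The range of $\theta(z_0)+Mz$ is exactly the set of integer points where $G$ is integral. The tuple $G(\theta(z_0)+Mz)$ proves (a). ∎

## 5. Rational varieties

An irreducible variety $X$ is *retract rational* over $\mathbb Q$ if some rational map $\mathbb A^m\dashrightarrow X$ over $\mathbb Q$ has a rational section over $\mathbb Q$. Rational and stably rational varieties have this property.

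**Theorem 2.** *Let $X\subset\mathbb A^n$ be defined by weighted homogeneous equations. Suppose that $X$ is retract rational over $\mathbb Q$ and nonsingular at its nonzero rational points. Then $X(\mathbb Z)$ is the range of a single $n$-tuple of integer-valued polynomials. In particular, this holds for the cone over any smooth projective variety which is rational over $\mathbb Q$, in any projective embedding.*

*Proof.* Resolve the map $\mathbb A^m\dashrightarrow X$ to a morphism $Y\to\mathbb P^n$ by blow-ups of $\mathbb P^m$ with smooth centres. Through any nonsingular $x\in X(\mathbb Q)$ there is a formal arc $\operatorname{Spec}\mathbb Q[[\varepsilon]]\to X$ whose generic point lies in the domain of the rational section. The arc lifts to $Y$ by properness. So $x$ is the image of a rational point of $Y$.

The preimage of $X$ in $Y$ is open, hence uniformly rational. Lemma 3(c) now gives a tuple of rational functions with rational range between $X(\mathbb Q)\setminus\{0\}$ and $X(\mathbb Q)$. Scaling by (1) adds the origin, and Theorem 1(a) applies. ∎

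For instance, a single tuple of integer-valued polynomials gives all integer solutions of each of the following equations.

1. $F(x_1,\dots,x_n)=uv$, for any nonsingular form $F$ of degree at least $2$.
2. $F(x_1,\dots,x_n)=G(y_1,\dots,y_m)$, for nonsingular forms of coprime degrees $a,b\ge2$. Indeed, with $x=\lambda(1,s)$ and $y=\mu(1,s')$, the equation expresses $\lambda^a\mu^{-b}$ as a rational function of $s,s'$. This monomial is part of a coordinate system on the torus, so the variety is rational.
3. $x_1^3+\dots+x_{2n}^3=0$, for $n\ge2$. This projective cubic contains the linear space $x_{2j}=-\omega x_{2j-1}$ $(1\le j\le n)$, where $\omega$ is a primitive cube root of unity, and its disjoint conjugate. Taking the third point on a line joining two conjugate points of these spaces gives the classical birational parametrization over $\mathbb Q$.

## 6. Cubic forms

Theorem 1 does not require the rational parametrization to have an inverse. We use this freedom for cubic forms, where no rationality assumption is needed. The two geometric constructions in the proof are classical: tangent lines along a linear subspace, and reflection in a point of the cubic.

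**Theorem 3.** *There is an integer $n_0$ such that, for every nonsingular cubic form $F$ over $\mathbb Q$ in $n\ge n_0$ variables, the set of integer zeros of $F$ is a finite union of ranges of tuples of polynomials with integer coefficients.*

*Proof.* We use two theorems of Birch. For large $n$, the form $F$ vanishes on a rational subspace $W$ of dimension $5$ [B1], and its rational zeros are dense in its real zeros [B2].

Let $X$ be the cone $F=0$. Write $F(x)=T(x,x,x)$ with $T$ symmetric and trilinear, and let $q_y$ be the quadratic form $z\mapsto T(y,z,z)$ on $W$. Nonsingularity means that $T(\cdot,z,z)\ne0$ for $z\ne0$. So the pairs $(y,z)$ with $z\in W\setminus0$ and $q_y(z)=0$ form a vector bundle over $W\setminus0$, which is uniformly rational. On this bundle $F(y+\tau z)=F(y)+3\tau T(y,y,z)$. Hence
$$(y,z)\longmapsto y-\frac{F(y)}{3T(y,y,z)}\,z\tag{11}$$
is a rational map to $X$.

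Let $\mathcal U\subset X(\mathbb R)$ be the open cone of points $x$ for which $q_x$ is nondegenerate and indefinite and $T(x,x,\cdot)$ is nonzero on $W$. If $x\in\mathcal U$ is rational, then $q_x$ is isotropic over $\mathbb Q$ by Meyer's theorem, and its rational zeros span $W$. One of them, $z$, has $T(x,x,z)\ne0$, and (11) maps $(x,z)$ to $x$. So finitely many rational ranges in $X(\mathbb Q)$ cover the rational points of $\mathcal U$.

We check that $\mathcal U$ is not empty. The forms $q_y$ have no common nontrivial complex zero. They therefore form a space of dimension at least $2$, whose general member is nondegenerate by Bertini's theorem. Some real $q_y$ is indefinite, since otherwise the connected set of nonzero real members would split into positive and negative semidefinite ones. Perturb $y$ so that $q_y$ is also nondegenerate and $T(y,y,\cdot)$ is nonzero on $W$. Choose a real zero $z$ of $q_y$ with $T(y,y,z)\ne0$. The image $x$ of $(y,z)$ under (11) has $q_x=q_y$ and $T(x,x,z)=T(y,y,z)$. Thus $x\in\mathcal U$. Being a nonempty open set of smooth real points, $\mathcal U$ is Zariski dense in $X$.

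For $p,x\in X$ put
$$\rho_p(x)=T(x,p,p)\,x-T(x,x,p)\,p\in X.$$
If both coefficients are nonzero, the line through $p$ and $x$ meets the projective cubic in three distinct points, and $\rho_p(x)$ is the third. In this case $\rho_p(\rho_p(x))$ is a nonzero multiple of $x$.

Let $x\ne0$ be a real point of $X$. The forms $T(x,x,\cdot)$ and $T(x,\cdot,\cdot)$ are nonzero and of degree less than $3$, so some $x'\in\mathcal U$ is a zero of neither. With $p=\rho_{x'}(x)$ we have $\rho_p(x)\in\mathcal U$. This remains true, with three distinct points on the line, when $p$ is replaced by a nearby rational zero and $x$ varies in a small neighbourhood.

The real projective cubic is compact, so finitely many rational points $p$ suffice. Every rational zero of $F$ is then of the form $\lambda\rho_p(x')$, with $p$ in this finite set, $\lambda\in\mathbb Q$, and $x'$ a rational point of $\mathcal U$. Theorem 1(b) applies. ∎
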